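\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Mah}{\mathfrak{M}}
\newcommand{\meas}{\mathrm{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title{On the Value-Distribution of Hurwitz Zeta-Functions,\\ Uniformly in the Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove an effective denseness theorem for the Hurwitz zeta-function $\zeta(s;\alpha)$ and its first $N$ derivatives, on every line $1/2<\sigma\le1$ and for every real parameter $\alpha\ne1/2$ in $(0,1)$. The proportion of shifts which approximate a given vector within $\eps$ is $\gg\eps^{2N+2}$, and this order is best possible. The bound holds from a height which is singly exponential in a power of $1/\eps$. No Diophantine condition is imposed on $\alpha$, and the constants do not depend on its arithmetic nature.

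\smallskip\noindent MSC 2020: 11M35
\end{abstract}

\section{Introduction and Statement of the Main Results}

For $0<\alpha\le1$, the Hurwitz zeta-function is the meromorphic continuation of the series
$$\zeta(s;\alpha)=\sum_{n\ge0}(n+\alpha)^{-s},\qquad \Re s>1.$$
The parameters $1$ and $1/2$ give Riemann's $\zeta(s)$ and $(2^s-1)\zeta(s)$.

Voronin \cite{V72} showed that the vectors $(\zeta^{(k)}(\sigma+i\tau))_{0\le k\le N}$, $\tau\in\R$, are dense in $\C^{N+1}$ when $1/2<\sigma\le1$. This was the forerunner of his universality theorem \cite{V75}, which Gonek \cite{Gon} and Bagchi \cite{Bag} extended to $\zeta(s;\alpha)$ with rational or transcendental $\alpha$. Quantitative results for $\zeta(s)$ go back to Good \cite{Good} and Voronin \cite{V88}; Voronin's bound for a shift achieving precision $\eps$ is doubly exponential. For the values of $\zeta(s)$ without derivatives there are strong discrepancy estimates by Lamzouri, Lester and Radziwi\l\l\ \cite{LLR}. Nakai \cite{Nak} has obtained effective results for rational parameters with odd prime denominator.

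If $\alpha$ is an algebraic irrational, the numbers $n+\alpha$ may satisfy multiplicative relations, and there is no Euler product to organize them. Sourmelidis and Steuding \cite[Theorem 1]{SS} proved an effective denseness theorem in this case. It applies for $\sigma\ge1-\xi$ with a constant $\xi<0.002$. It requires the degree of $\alpha$ to be bounded in terms of $\sigma$, and it omits an exceptional set of parameters which depends on $\eps$ and on the target. In the arXiv version, which we quote, the height is doubly exponential in a power of $1/\eps$, and the bound for the lower density of the shifts is about $Q^{-2Q}$ with $Q\gg\eps^{-8}$. Mine \cite{M1,M2} later reached the range $1/2<\sigma<1$, and also obtained a form of universality. His results are not effective, and they again omit a set of parameters depending on $\eps$ and on the target.

We prove an effective theorem for the whole range of $\sigma$, with no such exceptional set and with a density of the optimal order. It is not confined to algebraic parameters. Write $\meas$ for Lebesgue measure and $|\cdot|$ for the Euclidean norm. For $\ba=(a_0,\dots,a_N)\in\C^{N+1}$ put
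$$\mathcal M_T(\alpha,\ba,\eps)=\left\{\tau\in[T,2T]:\ |\zeta^{(k)}(\sigma+i\tau;\alpha)-a_k|<\eps\ \text{ for }k=0,\dots,N\right\}.$$

\begin{theorem}\label{T1}
Let $\sigma\in(1/2,1]$, $N\in\mathbb N_0$, $A\in(0,1)$, $B\ge1$ and $\eta>0$. There are effectively computable numbers $c,C>0$, depending only on these five quantities, with the following property. For every real $\alpha\in[A,1)$ with $\alpha\ne1/2$, every $|\ba|\le B$, every $\eps\in(0,1]$ and every
\begin{equation}\label{height}
T\ge\max\left\{\exp\left(C\eps^{-\frac2{2\sigma-1}-\eta}\right),\ \frac C{|\alpha-1/2|},\ \frac C{1-\alpha}\right\},
\end{equation}
we have
\begin{equation}\label{main}
\meas\left(\mathcal M_T(\alpha,\ba,\eps)\right)\ge c\,\eps^{2N+2}\,T.
\end{equation}
\end{theorem}

For algebraic parameters the exponent in \eqref{height} can be halved. As in \cite{SS}, we write $d(\alpha)$ and $H(\alpha)$ for the degree and the naive height.

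\begin{theorem}\label{T2}
If $\alpha$ in Theorem \ref{T1} is algebraic, then \eqref{height} may be replaced by
$$T\ge\exp\left(C\big(d(\alpha)+\log H(\alpha)\big)\,\eps^{-\frac1{2\sigma-1}-\eta}\right),$$
with $c$ and $C$ still independent of $\alpha$.
\end{theorem}

The order $\eps^{2N+2}$ cannot be improved, and the parameters $1/2$ and $1$ must be excluded. We do not claim that the height is optimal. These points are discussed in Section \ref{remarks}.

The proof replaces $\alpha$ by a nearby number $\beta$ whose exact multiplicative relations account for the approximate relations of $\alpha$. This leads to a random model of the kind constructed in \cite{M1}. We translate the random character along a family with $2N+2$ real parameters and show that, with probability bounded below, some member of the family gives the value $\ba$ \emph{exactly}. Invariance of Haar measure then produces the factor $\eps^{2N+2}$. For all but finitely many $\beta$ the family comes from the absolute values of $\Q(\beta)$. For the remaining ones we combine Cassels' use of large prime divisors \cite{Cas} with a counting argument for Sidon sets, or else use Euler products.

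Section \ref{prelim} collects the tools. Section \ref{aux} contains the lower bound in the model and the comparison with real shifts, and Section \ref{proofs} combines the two.

\section{Preliminaries}\label{prelim}

We fix $\sigma,N,A,B$ and $\eta\le1$, and assume $\alpha\in[A,1]$ and $|\ba|\le B$. Constants may depend on the five fixed quantities; any further dependence is indicated. Every constant below can be computed effectively. Put $r=2N+2$, identify $\C^{N+1}$ with $\R^r$, and let $\B$ be its closed unit ball. Set
$$\be(t)=\big(1,-t,\dots,(-t)^N\big),\qquad \bv(y)=y^{-\sigma}\be(\log y),\qquad \bv_n=\bv(n+\alpha),$$
$$Z(\tau)=\big(\zeta^{(k)}(\sigma+i\tau;\alpha)\big)_{0\le k\le N},\qquad Z_M(\tau)=\sum_{0\le n\le M}(n+\alpha)^{-i\tau}\bv_n .$$
For each $j$ the series $\sum_n|\bv_n|^2\log^j(n+2)$ converges uniformly in $\alpha$.

\begin{lemma}\label{trunc}
If $T\ge8$ and $1\le M\le T$, then $\int_T^{2T}|Z(\tau)-Z_M(\tau)|^2\,\mathrm d\tau\ll TM^{1/2-\sigma}$.
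\end{lemma}

\begin{proof}
For $1/2\le\Re s\le2$ and $2\pi\le|\Im s|\le\pi T$ we have, uniformly in $\alpha$,
$$\zeta(s;\alpha)=\sum_{0\le n\le T}(n+\alpha)^{-s}+\frac{T^{1-s}}{s-1}+O\big(T^{-\Re s}\big);$$
see \cite[Chapter III, \S2]{KV}. Cauchy's formula gives $Z(\tau)=Z_T(\tau)+O(T^{-1/2})$ on $[T,2T]$. By the mean value theorem of Montgomery and Vaughan \cite{MV}, the integral of $|Z_T-Z_M|^2$ is $\sum_{M<n\le T}|\bv_n|^2(T+O(n))\ll TM^{1/2-\sigma}$.
\end{proof}

The next lemma is a form of Cassels' lemma \cite{Cas}. We include the classical argument.

\begin{lemma}\label{cassels}
Let $\beta$ be algebraic of degree $d\ge2$ and let $y\ge y_0(\beta)$. For at least $y/3$ integers $n\in(y,2y]$ there is a prime ideal $\mathfrak p$ of $\Q(\beta)$, lying over a prime $p>2y$, with $\ord_{\mathfrak p}(n+\beta)>0$.
\end{lemma}

\begin{proof}
Let $P$ be the minimal polynomial of $-\beta$ over $\Z$, so that $P(n)$ is the norm of $n+\beta$ times the leading coefficient. Let $\varrho(m)$ count the roots of $P$ modulo $m$. It is classical that $\varrho(p^k)\ll_\beta1$ and $\sum_{p\le y}\varrho(p)p^{-1}\log p=\log y+O_\beta(1)$; see \cite{Nag}. We have $\sum_{y<n\le2y}\log|P(n)|=dy\log y+O_\beta(y)$, and the primes $p\le2y$ contribute at most
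$$\sum_{p\le2y}\log p\sum_{k\ll_\beta\log y/\log p}\varrho(p^k)\left(\frac y{p^k}+1\right)=y\log y+O_\beta(y).$$
Hence at least $(1-1/d-o(1))y$ of the values $P(n)$ have a prime factor $p>2y$.
\end{proof}

The following lemma is the reason why no Diophantine hypothesis is needed. For $\mathbf k\in\Z^{M+1}$ put $\lambda_{\mathbf k}(y)=\sum_{n\le M}k_n\log(n+y)$.

\begin{lemma}\label{approx}
Let $M\ge1$ and $D\ge D_0(A)$. There are a real number $\beta$ with $|\alpha-\beta|\le e^{-D}$ and a number $T_0\ge1$ with $\log T_0\ll D^2\log(M+2)$ such that
\begin{equation}\label{fourier}
\left|\frac1{T_0}\int_0^{T_0}e^{-it\lambda_{\mathbf k}(\alpha)}\,\mathrm dt-\mathbf 1_{\lambda_{\mathbf k}(\beta)=0}\right|\le e^{-3D}\qquad\text{whenever }\sum_n|k_n|\le D.
\end{equation}
For algebraic $\alpha$ one may instead take $\beta=\alpha$ and $\log T_0\ll(d(\alpha)+\log H(\alpha))D\log(M+2)$.
\end{lemma}

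\begin{proof}
Put $\mathcal L=D\log(M+2)$. For $\mathbf k\ne\mathbf 0$ as in \eqref{fourier}, the polynomial
$$P_{\mathbf k}(y)=\prod_{k_n>0}(n+y)^{k_n}-\prod_{k_n<0}(n+y)^{-k_n}$$
is non-zero and has degree at most $D$. Its length, the sum of the absolute values of its coefficients, is at most $e^{2\mathcal L}$. Moreover $|\lambda_{\mathbf k}(y)|\ge e^{-\mathcal L}|P_{\mathbf k}(y)|$ for $0<y\le2$.

Let $\beta\in\C$ be algebraic, with minimal polynomial $f$, degree $d$ and Mahler measure $\Mah$, and put $\bK=\bK(\beta)=d\mathcal L+D\log\Mah$. If $P$ is an integer polynomial with $P(\beta)\ne0$, then the resultant of $f$ and $P$ is a non-zero integer. This gives Liouville's inequality $|P(\beta)|\ge\operatorname{length}(P)^{1-d}\Mah^{-\deg P}$. Since $f'$ has length at most $4^d\Mah$, we obtain
\begin{equation}\label{liou}
|P_{\mathbf k}(\beta)|\ge e^{-2\bK}\ \text{ if }P_{\mathbf k}(\beta)\ne0,\qquad |f'(\beta)|\ge e^{-2\bK}\ \text{ if }d\le D.
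\end{equation}
The Mahler measure is multiplicative and does not exceed the length. So the values of $\bK$ belonging to the irreducible factors of a given $P_{\mathbf k}$, counted with multiplicity, have sum at most $3D\mathcal L$.

Suppose first that a root $\beta$ of some $P_{\mathbf k}$ satisfies $|\alpha-\beta|\le e^{-12\bK}$. Then $\beta$ is real, since otherwise $|f'(\beta)|\le|\beta-\overline\beta|\,3^d\Mah<e^{-2\bK}$. Take $T_0=e^{7\bK}$. For every $\mathbf k$ in \eqref{fourier} we have $|\lambda_{\mathbf k}(\alpha)-\lambda_{\mathbf k}(\beta)|\le e^{-11\bK}$, while $\lambda_{\mathbf k}(\beta)$ is either zero or at least $e^{-3\bK}$ in absolute value. In both cases the left-hand side of \eqref{fourier} is at most $4e^{-4\bK}\le e^{-3D}$. The same computation with $\beta=\alpha$ proves the last assertion of the lemma.

Suppose now that there is no such root. If $f$ is an irreducible factor of $P_{\mathbf k}$ and $\beta$ is its root nearest to $\alpha$, then $|\alpha-\beta'|\ge|\beta-\beta'|/2$ for its other roots $\beta'$. By \eqref{liou},
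$$|f(\alpha)|\ge2^{1-d}|\alpha-\beta||f'(\beta)|\ge e^{-15\bK(\beta)}.$$
Therefore $|\lambda_{\mathbf k}(\alpha)|\ge e^{-46D\mathcal L}$ for all $\mathbf k\ne\mathbf 0$ in question. We may take $T_0=e^{50D\mathcal L}$ and any transcendental $\beta$ close enough to $\alpha$.
\end{proof}

We shall use Brouwer's fixed point theorem in the following form. If $G:\B\to\C^{N+1}$ is continuous and $R>0$, then
\begin{equation}\label{brouwer}
\sup_{w\in\B}|G(w)-Rw|\le R-|z|\quad\Longrightarrow\quad z\in G(\B).
\end{equation}
Indeed, $w\mapsto w+(z-G(w))/R$ maps $\B$ into itself. The next two lemmas provide such maps. The use of Lagrange interpolation follows \cite{Good,SS}.

\begin{lemma}\label{vander}
Let $\Lambda_0>1$. Let $\mu_0,\dots,\mu_N$ be finitely supported positive measures on $[1,\infty)$, each of mass at least $m$, such that $t'\ge\Lambda_0t$ whenever $t\in\operatorname{supp}\mu_j$, $t'\in\operatorname{supp}\mu_{j'}$ and $j<j'$. Put $V_j=\int\be\,\mathrm d\mu_j$. There is $c_0=c_0(N,\Lambda_0)>0$ such that, for $0<R\le c_0m$, there are $1$-Lipschitz functions $\theta_{jl}:\B\to[-2\pi,2\pi]$ with
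$$\sum_{j=0}^N\sum_{l=1}^4e^{i\theta_{jl}(w)}V_j=Rw\qquad(w\in\B).$$
\end{lemma}

\begin{proof}
For $y\in\R^{N+1}$ let $P(t)=y\cdot\be(t)$. Then $y\cdot V_j$ is the mass of $\mu_j$ times $P(t_j)$, for some $t_j$ in the convex hull of its support. The Lagrange basis polynomials for these nodes have coefficients bounded by
$$\prod_{j'\ne j}\frac{1+t_{j'}}{|t_j-t_{j'}|}\le\left(\frac2{1-1/\Lambda_0}\right)^N.$$
So $|y|\ll_{\Lambda_0}m^{-1}\max_j|y\cdot V_j|$, and the real matrix $(V_0,\dots,V_N)$ has an inverse of norm $O_{\Lambda_0}(1/m)$. For $R\le c_0m$ we can thus write $Rw=\sum_jz_jV_j$ with linear forms $z_j=z_j(w)$ of norm at most $1$. As the four phases we take $\pm\arccos(\frac12\Re z_j)$ and $\frac\pi2\pm\arccos(\frac12\Im z_j)$.
\end{proof}

\begin{lemma}\label{steer}
Let $\mathcal Y$ be either $\{n+\alpha:n\ge0\}$ or the set of all primes beyond a given bound in a reduced residue class. Let $R>0$. For all sufficiently large $P$, independently of $\alpha$, there are $1$-Lipschitz functions $\theta_y:\B\to[-2\pi,2\pi]$ with
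$$\Big|\sum_{y\in\mathcal Y,\ y\le P}e^{i\theta_y(w)}\bv(y)-Rw\Big|^2\ll\sum_{y\in\mathcal Y}|\bv(y)|^2\qquad(w\in\B).$$
The implied constant depends only on $N$.
\end{lemma}

\begin{proof}
As $\sum y^{-\sigma}$ diverges, we can choose finite sets $\mathcal Y_0,\dots,\mathcal Y_N\subset\mathcal Y$ such that Lemma \ref{vander} applies, with $\Lambda_0=2$, to the measures having mass $y^{-\sigma}/4$ at $\log y$ for $y\in\mathcal Y_j$. Distribute each $\mathcal Y_j$ at random into four classes, and give the $l$-th class the phase $\theta_{jl}$. Give the remaining $y\le P$ independent uniformly distributed constant phases. The sum of $\bv(y)$ over each class has mean $V_j$, the remaining terms have mean zero, and all variances are at most $\sum|\bv(y)|^2$. Hence some outcome has the required property.
\end{proof}

We now describe the random model. Let $u_0,u_1,\dots$ be distinct elements of a countable abelian group $\Gamma$, and let $X$ be a character of $\Gamma$ chosen according to Haar measure. Then $\E X(\gamma)=\mathbf 1_{\gamma=1}$, so the $X(u_n)$ are orthonormal. By the \emph{model of} a real number $\beta>0$ we mean the multiplicative group $\Gamma$ of positive elements of $\Q(\beta)$, with $u_n=n+\beta$; compare \cite[Theorem 1.1]{M1}. For rational $\beta$ we also need the \emph{extended model}
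$$\Gamma=(\Q_{>0},\cdot)\times(\Q,+),\qquad u_n=\Big(n+\beta,\ \frac1{n+\beta}\Big).$$
A \emph{twist} is a sequence $\omega=(\omega_n)$ of complex numbers of modulus one. Given $\omega$ and $M$, put
$$F(X)=\sum_{n\le M}\omega_nX(u_n)\bv_n.$$

The proof of the next lemma uses the divisor argument of Heap, Sahay and Wooley \cite{HSW}. We need it uniformly in $\beta$.

\begin{lemma}\label{moments}
In the model of any $\beta>0$ we have, for $k\in\mathbb N$, $M\ge2$ and $b_n\in\C$,
$$\E\Big|\sum_{n\le M}b_nX(u_n)\Big|^{2k}\ll_kM\Big(\sum_{n\le M}|b_n|^2\Big)^k.$$
\end{lemma}

\begin{proof}
By Cauchy's inequality it suffices to show that each $\gamma$ has $O_k(M)$ representations $u_{n_1}\cdots u_{n_k}$ with all $n_j\le M$. If there are more than $k!$, then $\beta$ is a root of a non-zero integer polynomial of degree less than $k$ and height $M^{O_k(1)}$. The minimal polynomial $P$ of $-\beta$ then obeys bounds of the same kind. Taking norms, we see that $P(n_1)\cdots P(n_k)$ is a non-zero integer of size $M^{O_k(1)}$ determined by $\gamma$. Since $P$ takes each value fewer than $k$ times, the divisor bound completes the proof.
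\end{proof}

Let $\nu:\Gamma\to\R^J$ be a homomorphism and $\mathcal Q=[-2\pi,2\pi]^J$. For $\theta\in\mathcal Q$ put
$$\Phi_X(\theta)=F\big(Xe^{i\theta\cdot\nu}\big)=\sum_{n\le M}\omega_nX(u_n)e^{i\theta\cdot\nu(u_n)}\bv_n.$$
Sobolev's inequality states that, for smooth $\Psi$,
\begin{equation}\label{sob}
\|\Psi\|_{C^2(\mathcal Q)}^2\ll_J\sum_{|\mathbf j|\le J+2}\int_{\mathcal Q}|\partial^{\mathbf j}\Psi|^2\,\mathrm d\theta.
\end{equation}
If $|\nu(u_n)|\le L\log(n+2)$ for all $n$, it follows that any orthonormal random variables $Y_n$ and vectors $\mathbf b_n$ satisfy
\begin{equation}\label{max}
\E\Big\|\sum_nY_ne^{i\theta\cdot\nu(u_n)}\mathbf b_n\Big\|_{C^2(\mathcal Q)}^2\ll_{J,L}\sum_n|\mathbf b_n|^2\log^{2J+4}(n+2).
\end{equation}
An \emph{$L$-family} consists of such a $\nu$, with $J\le L$, and an $L$-Lipschitz map $\theta:\B\to\mathcal Q$. Neither depends on $X$. We write $G_X(w)=\Phi_X(\theta(w))$.

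\begin{lemma}\label{fine}
If there is an $L$-family with $\Prob(\ba\in G_X(\B))\ge1/L$, then $\Prob(|F-\ba|<\eps)\gg_L\eps^r$ for all $\eps\in(0,1]$.
\end{lemma}

\begin{proof}
By \eqref{max} there is $K=K(L)\geq 1$ such that $G_X$ is $K$-Lipschitz outside an event of probability $1/(2L)$. So, with probability at least $1/(2L)$, the set $\{w\in\B:|G_X(w)-\ba|<\eps\}$ has volume $\gg(\eps/K)^r$. For each fixed $w$, the invariance of Haar measure shows that $G_X(w)$ has the same law as $F$. Now apply Fubini's theorem.
\end{proof}

The next lemma supplies homomorphisms with bounds which do not depend on the degree or the height of $\beta$.

\begin{lemma}\label{tame}
For every $M_2\in\mathbb N$ there are $M_1$ and $L$, depending only on $M_2$ and $N$, with the following property. In the model of any $\beta>0$ there are a homomorphism $\nu:\Gamma\to\R^r$ and indices $M_2<n_1<\dots<n_r\le M_1$ such that $\nu(u_n)=0$ for $n\le M_2$, $\nu(u_{n_j})$ is the $j$-th unit vector, and $|\nu(u_n)|\le L\log(n+2)$ for all $n$.
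\end{lemma}

\begin{proof}
If $\beta$ is transcendental, take $n_j=M_2+j$ and the orders of vanishing of rational functions at the points $-n_j$. Now let $\beta$ be algebraic of degree $d$. Let $h$ be the absolute logarithmic Weil height; for its elementary properties see \cite[\S1.5]{BG}. Let $v$ run over the places of $\Q(\beta)$, with local degrees $d_v$ and with $|\cdot|_v$ extending the usual absolute values of $\Q$. The map
$$\psi(\gamma)=\frac1{1+h(\beta)}\Big(\frac{d_v}d\log|\gamma|_v\Big)_v$$
is a homomorphism into $\ell^1$, and $\|\psi(\gamma)\|=2h(\gamma)/(1+h(\beta))$ by the product formula. Thus $\psi_n=\psi(u_n)$ satisfies $\|\psi_n\|\ll\log(n+2)$.

For distinct $m,n\le M_1$ let $z_{mn}=u_n/u_m$. Since $\beta=(n-m)/(z_{mn}-1)-m$, we have $h(\beta)\le h(z_{mn})+O(\log M_1)$. So $h(z_{mn})\ge1$ implies $\|\psi_n-\psi_m\|\ge\delta$, where $\delta$ is a small absolute constant divided by $\log M_1$. On the other hand, if $h(z_{mn})<1$ and $h(z_{mn'})<1$, then the rational number
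$$\frac{n-m}{n'-m}=\frac{z_{mn}-1}{z_{mn'}-1}$$
has height less than $2+2\log2$. For each $m$ there are therefore only $O(1)$ indices $n$ with $h(z_{mn})<1$. Hence $\gg M_1$ of the points $\psi_0,\dots,\psi_{M_1}$ are $\delta$-separated.

Put $k=M_2+1+r$. In a normed space of dimension at most $k$, a ball of radius $O(\log M_1)$ contains only $O_k((\log M_1)^{2k})$ points which are $\delta/3$-separated. So, if $M_1$ is large in terms of $k$, no subspace of dimension at most $k$ comes within $\delta/3$ of all our points. We may then choose $m_1,\dots,m_k\le M_1$ such that each $\psi_{m_j}$ has distance at least $\delta/3$ from the span of its predecessors. By the Hahn--Banach theorem there are functionals $g_j$ of norm one which vanish on these predecessors and satisfy $g_j(\psi_{m_j})\ge\delta/3$. The triangular matrix $(g_j(\psi_{m_l}))$ has an inverse bounded in terms of $k$. Thus the $g_j\circ\psi$ span a $k$-dimensional space of homomorphisms $\phi:\Gamma\to\R$, each satisfying
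$$|\phi(u_n)|\ll_k\log(n+2)\max_{m\le M_1}|\phi(u_m)|\qquad(n\ge0).$$
Take an $r$-dimensional subspace which vanishes at $u_0,\dots,u_{M_2}$, with basis $\phi_1,\dots,\phi_r$. Choose $n_1<\dots<n_r\le M_1$ so as to maximize $|\det(\phi_j(u_{n_l}))|$, and let $\nu_1,\dots,\nu_r$ be the basis with $\nu_j(u_{n_l})=\mathbf 1_{j=l}$. Cramer's rule gives $|\nu_j(u_m)|\le1$ for $m\le M_1$, and the lemma follows.
\end{proof}

Part (i) of our last preliminary lemma says that the $u_n$ form a Sidon set. It fails in the ordinary model of a rational number, which is why we introduced the extended one.

\begin{lemma}\label{sidon}
Consider the model of an algebraic irrational $\beta$, or the extended model of a rational $\beta$. Let $\gamma\in\Gamma$.
\begin{enumerate}
\item[(i)] If $u_ku_l=u_mu_n$, then $\{k,l\}=\{m,n\}$.
\item[(ii)] For $k\ge2$, at most $k$ of the $u_m$ have the form $\gamma u_n^k$.
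\item[(iii)] For finite $\mathcal U,\mathcal V\subset\Gamma$, at most $|\mathcal V|+|\mathcal U||\mathcal V|^{1/2}$ of the $u_m$ lie in $\gamma\,\mathcal U\mathcal V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In both models the equation gives $k+l=m+n$ and $kl=mn$.

(ii) In the irrational case, apply an embedding with $\beta'\ne\beta$ and subtract. We obtain $\gamma(n+\beta)^k-\gamma'(n+\beta')^k=\beta-\beta'$. The coefficients of $n^k$ and $n^{k-1}$ on the left cannot both vanish, so there are at most $k$ solutions $n$. In the rational case write $\gamma=(g,g')$ and $y=n+\beta$. Then $gg'y^k+kgy^{k-1}=1$, with the same conclusion.

(iii) This is the argument of K\H ov\'ari, S\'os and Tur\'an \cite{KST}. Join $x\in\mathcal U$ to $y\in\mathcal V$ if $\gamma xy$ is one of the $u_m$. By (i), this bipartite graph has no cycle of length four. Hence $\sum_{y\in\mathcal V}\binom{\deg y}2\le\binom{|\mathcal U|}2$, and Cauchy's inequality gives the stated bound for the number of edges.
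\end{proof}

\section{Two Auxiliary Theorems}\label{aux}

Let $p(\tau)$ denote the probability $\Prob(|F-\ba|<\eps)$ in the model of $\beta$, for the twist $\omega_n=(n+\alpha)^{-i\tau}$.

\begin{theorem}\label{T3}
There are positive constants $\delta_0$, $M_*$ and $C_0$ such that
$$\int_T^{2T}p(\tau)\,\mathrm d\tau\gg\eps^rT$$
whenever $|\alpha-\beta|\le\delta_0$, $M\ge M_*$, $0<\eps\le1$ and $T\min\{|\alpha-1/2|,1-\alpha\}\ge C_0$.
\end{theorem}

The proof rests on three constructions of families. Let $\mathcal E(M_0)$ be the set of those $\beta>0$ which satisfy a relation
$$\prod_{n\le M_0}(n+\beta)^{k_n}=1,\qquad k_n\in\Z,\quad0<\max_n|k_n|\le M_0.$$
This is a finite, computable set of algebraic numbers. Outside such a set the first few $X(u_n)$ behave as if they were independent, an observation already used in \cite{SS,M2}. Here $M_0$ will not depend on $\eps$.

\begin{lemma}\label{generic}
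There are constants $M_0$ and $L$ such that, in the model of any $\beta\notin\mathcal E(M_0)$, for every $M\ge M_0$ and every twist, there is an $L$-family with $\Prob(\ba\in G_X(\B))\ge1/L$.
\end{lemma}

\begin{proof}
Let $K$ be a constant with $\sum_n|\bv_n|^2\le K^2$. By Lemma \ref{steer} and \eqref{brouwer}, there is $M_2$ such that every vector of length at most $B+(r+2)K$ equals $\sum_{n\le M_2}y_n\bv_n$ for some $|y_n|=1$. Take $M_1$, $\nu$ and $n_1,\dots,n_r$ from Lemma \ref{tame}. For an arbitrary $M_3\ge M_1$ we choose unimodular coefficients in
$$\Phi^*(\theta)=\sum_{n\le M_3}y_ne^{i\theta\cdot\nu(u_n)}\bv_n$$
in three steps. No implied constant depends on $M_3$ or $\beta$.

First consider the indices $M_2<n\le M_3$ other than the $n_j$. A random choice and \eqref{max} show that these terms can be given a sum which has length at most $2K$ at $\theta=0$ and has $C^2$-norm $O(1)$.

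Next put $y_{n_j}=\pm z_j$, where $z_j=1$ for $j\le N+1$ and $z_j=i$ otherwise. The $j$-th column of the real Jacobian matrix $\mathcal D$ of $\Phi^*$ at $0$ is $\pm iz_j\bv_{n_j}$ plus a vector independent of the signs. So the average of $\det\mathcal D$ times the product of the signs equals $\det(iz_1\bv_{n_1},\dots,iz_r\bv_{n_r})$. Up to sign and the factors $(n_j+\alpha)^{-\sigma}$, this is a product of two Vandermonde determinants with nodes $\log(n_j+\alpha)$. As $n_j\le M_1$, some choice of signs gives $|\det\mathcal D|\gg1$.

Finally choose the $y_n$ with $n\le M_2$ so that $\Phi^*(0)=\ba$. These terms do not depend on $\theta$, so $\mathcal D$ is unaffected.

We now have $\Phi^*(\theta)=\ba+\mathcal D\theta+O(|\theta|^2)$ and $\|\mathcal D^{-1}\|\ll1$. Apply \eqref{brouwer} with $z=0$ to the map $w\mapsto\mathcal D^{-1}(\Phi_X(\rho w)-\ba)$. This gives constants $\rho,\delta\in(0,1)$ such that
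\begin{equation}\label{close}
\sup_{\mathcal Q}|\Phi_X-\Phi^*|\le\delta\quad\Longrightarrow\quad\ba\in\Phi_X(\rho\B).
\end{equation}
To estimate the probability of this event, use the product of Fej\'er kernels
$$W(X)=\prod_{n\le M_3}\ \sum_{|k|<Q}\Big(1-\frac{|k|}Q\Big)\big(\overline{y_n}\,\omega_nX(u_n)\big)^k,\qquad0\le W\le Q^{M_3+1}.$$
Suppose $M_0\ge\max\{M_3,Q\}$. Since $\beta\notin\mathcal E(M_0)$, we have $\E W=1$ and $\E\big(W|\omega_nX(u_n)-y_n|^2\big)=2/Q$ for $n\le M_3$. For the same reason the $X(u_n)$ with $M_3<n\le M_0$ remain orthonormal with respect to the weight $W$. Writing $\Sigma(y)=\sum_{n>y}|\bv_n|^2\log^{2r+4}(n+2)$, we deduce from \eqref{max} that
$$\E\Big(W\sup_{\mathcal Q}|\Phi_X-\Phi^*|^2\Big)\ll\frac1Q\Big(\sum_{n\le M_3}|\bv_n|\Big)^2+\Sigma(M_3)+Q^{M_3+1}\Sigma(M_0).$$
Choose $M_3$, then $Q$, then $M_0$ so large that the left-hand side is at most $\delta^2/2$. The hypothesis of \eqref{close} then holds with probability at least $\frac12Q^{-M_3-1}$. The family is given by $\nu$ and $\theta(w)=\rho w$.
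\end{proof}

The second construction works whatever relations the $u_n$ satisfy.

\begin{lemma}\label{special}
Consider the model of an algebraic irrational $\beta$, or the extended model of a rational $\beta$. There is $L=L(\beta)$ and an $L$-family such that, for every $M\ge L$ and every twist, the following holds with probability at least $1/L$: each continuous map $G$ on $\B$ with $\sup|G-G_X|\le2$ takes the value $\ba$. In the extended model, $\nu$ depends only on the first coordinate.
\end{lemma}

\begin{proof}
We use parameters $\Lambda\ge\Lambda_0>1$, $b\in(0,1/8]$ and $x$. Here $\Lambda_0$ depends only on $\sigma$ and $N$, and $x$ is large in terms of $\Lambda$. Implied constants may depend on $\beta$, but not on $\Lambda,b,x$ unless indicated. Put $\ell=\Lambda^{2N+1}$ and
$$I_j=\left\{n:\ x^{\Lambda^{2j}}<n+\alpha\le x^{\Lambda^{2j+1}}\right\}\qquad(0\le j\le N).$$

\emph{Step 1: terms with a prime of their own.} We find sets $S_j\subset I_j$ with union $S$, integers $e_j\ge1$, and homomorphisms $o_n:\Gamma\to\Z$ for $n\in S$ with the following properties. All $o_n(u_m)$ are non-negative,
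\begin{equation}\label{own}
o_n(u_{n'})=e_j\mathbf 1_{n=n'}\quad(n\in S_j,\ n'\in S),\qquad\Omega(m):=\sum_{n\in S}o_n(u_m)\ll\frac{\log(m+2)}{\log x},
\end{equation}
and
\begin{equation}\label{mass}
\sum_{n\in S_j}\frac1{n+\alpha}\gg\begin{cases}\log\Lambda&\text{if $\beta$ is rational,}\\ \ell^{-1}\log x&\text{otherwise.}\end{cases}
\end{equation}
If $\beta=a/q$ in lowest terms, take those $n\in I_j$ for which $qn+a$ is prime. Let $o_n$ be the valuation of the first coordinate at this prime, and let $e_j=1$. Then \eqref{own} is clear, and \eqref{mass} is Mertens' theorem for progressions.

If $\beta$ is irrational, start with those $n\in I_j$ for which $n+\beta$ has a prime divisor $\mathfrak p_n$ over a prime $p>n$, and let $o_n=\ord_{\mathfrak p_n}$. The $\mathfrak p_n$ are distinct, because $n$ is the least non-negative integer congruent to $-\beta$ modulo $\mathfrak p_n$. For large $x$ the number $\beta$ is integral above all these $p$. Taking norms therefore gives the bound for $\Omega(m)$, and also $o_n(u_n)\ll1$. By Lemma \ref{cassels}, we may restrict each $I_j$ to a single value $o_n(u_n)=e_j$ and retain a sum $s_j=\sum(n+\alpha)^{-1}\gg\log x$. Now keep each $n$ independently with probability $\pi_0$, and delete a kept $n$ if $o_{n'}(u_n)>0$ for another kept $n'$. In $I_j$ the kept sum has mean $\pi_0s_j$ and variance $O(1/x)$. The deleted sum has mean $O(\ell\pi_0^2s_j)$, since $\Omega(n)\ll\ell$. If $\pi_0$ is a small multiple of $1/\ell$, some outcome leaves at least $\pi_0s_j/4$ in every $I_j$.

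\emph{Step 2: the terms to be controlled.} Independently for each $n\in S_j$, put $n$ into one of four sets $S_{j1},\dots,S_{j4}$, each with probability $b$, or into none of them. Let $S'$ be the union of these sets, and put
$$\nu=\Big(\sum_{n\in S_{jl}}o_n\Big)_{j,l},\qquad J=4N+4.$$
For $z\in\C^{N+1}$ write $\tilde z=(z_k/(\log x)^k)_{0\le k\le N}$, so that $|\tilde z|\le|z|$. Let $\Psi_X$ be the part of $\tilde\Phi_X$ formed by the terms with $m\notin S'$.

We bound $\sup_{\mathcal Q}|\Psi_X|^2$ by \eqref{sob} and take the expectation conditional on $(X(u_n))_{n\in S'}$. Integration over $\mathcal Q$ removes the pairs $m,m'$ with $\nu(u_m)\ne\nu(u_{m'})$. The conditional expectation removes those for which $u_m/u_{m'}$ is not in the group generated by the $u_n$, $n\in S'$. With $W_m=|\tilde\bv_m|(1+\Omega(m))^{J+2}$ we have $\sum W_m^2\ll1$, and so
\begin{equation}\label{cond}
\E\Big(\sup_{\mathcal Q}|\Psi_X|^2\ \Big|\ (X(u_n))_{n\in S'}\Big)\ll1+\mathcal R,\qquad\mathcal R=\sum W_mW_{m'}.
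\end{equation}
Here $\mathcal R$ is summed over all surviving pairs $m\ne m'$ outside $S'$, without the restriction $m,m'\le M$. Thus it depends neither on $M$ nor on the twist. Each surviving pair satisfies
\begin{equation}\label{rel}
u_m\prod_{n\in S}u_n^{-f_n}=u_{m'}\prod_{n\in S}u_n^{-f'_n},\qquad\sum_nf_n=\sum_nf_n'=k\ge2,
\end{equation}
where $f,f'\in\mathbb N_0^S$ have disjoint supports, both contained in $S'$. The two sums agree because $\nu(u_m)=\nu(u_{m'})$. The case $k=1$ is excluded by Lemma \ref{sidon}(i), as $m\notin S'$ and $m\ne m'$.

\emph{Step 3: counting the relations.} Consider all pairs which satisfy \eqref{rel} with disjoint supports in $S$ of sizes $h$ and $h'$. Applying $o_n$ shows that the pair determines $f$ and $f'$, and that $f_n\le o_n(u_m)$. In particular such a pair occurs in $\mathcal R$ with probability at most $(4b)^{h+h'}$.

Given $m$, there are at most $2^{\Omega(m)}$ choices for $f$. Each fixes $k\le\Omega(m)$ and the left-hand side $\gamma$ of the first equation in \eqref{rel}. There are then at most $2^k$ choices for the list $k_1,\dots,k_{h'}$ of non-zero values of $f'$, and
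$$u_{m'}=\gamma u_{n_1}^{k_1}\cdots u_{n_{h'}}^{k_{h'}},\qquad n_1,\dots,n_{h'}\in S.$$
For $h'=1$ this allows at most $k$ values of $m'$, by Lemma \ref{sidon}(ii). For $h'\ge2$ it allows at most $2|S|^{3h'/4}$, by Lemma \ref{sidon}(iii) with $|\mathcal U|\le|S|^{\lfloor h'/2\rfloor}$ and $|\mathcal V|\le|S|^{\lceil h'/2\rceil}$. So $m$ has at most $8^{\Omega(m)}\Delta_{h'}(U')$ partners with $U'\le m'+1<2U'$, where
$$\Delta_1(U)=1,\qquad\Delta_h(U)=\min\big\{U,\ 2x^{3\ell h/4}\big\}\quad(h\ge2).$$
The same holds with $m$ and $m'$ interchanged. In each dyadic box we use the geometric mean of the two resulting bounds for the number of pairs. By \eqref{own}, both $8^{\Omega(m)}$ and $(m+1)^\sigma W_m$ are $\ll(m+1)^{O(1/\log x)}$. It follows that the mean of $\mathcal R$ over the choice of the $S_{jl}$ is $O(\Theta^2)$, where
$$\Theta=\sum_{h\ge1}(4b)^h\sum_{U=1,2,4,\dots}U^{1/2-\sigma+\kappa}\Delta_h(U)^{1/2},\qquad\kappa=\frac{C_1}{\log x},$$
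and $C_1$ is a constant. The term $h=1$ is $O(1)$. For $h\ge2$ and $0<\rho\le1/2$ we have
\begin{equation}\label{interp}
\Delta_h(U)^{1/2}\ll U^{1/2-\rho}x^{3\ell\rho h/4}.
\end{equation}

\emph{Step 4: choice of the parameters.} We show that one can have $\Theta\ll1$ while
$$m_0=b\min_j\sum_{n\in S_j}(n+\alpha)^{-\sigma}$$
exceeds any prescribed number.

If $\sigma<1$, fix $\rho\in(1-\sigma,1/2]$ and $\Lambda=\Lambda_0>1$ with $3\ell\rho/4<1-\sigma$. Put $b=x^{-\mu}$, with $\mu$ strictly between these last two numbers. Then \eqref{interp} gives $\Theta\ll1$, and $m_0\gg x^{1-\sigma-\mu}$ by \eqref{mass}.

If $\sigma=1$ and $\beta$ is irrational, take $\Lambda=2$, $\rho=2\kappa$ and $b=(\log x)^{-2/3}$. Then $x^{3\ell\rho/4}\ll1$ and $\sum_UU^{-\kappa}\ll\log x$. Hence $\Theta\ll1+b^2\log x\ll1$, and $m_0\gg(\log x)^{1/3}$.

If $\sigma=1$ and $\beta=a/q$, take $b=1/8$ and $\Lambda\geq 2$ large, so that $m_0\gg\log\Lambda$. Here we need a better $\Delta_h$. Given $m$ and $f$, the first coordinate of \eqref{rel} says that $qm'+a=gp_1\cdots p_k$, with a fixed positive integer $g$ and primes $x\le p_t\le x^{2\ell}$. Let $y_1$ be the product of $\lfloor k/2\rfloor$ of these primes and $y_2$ the product of the others. Then $y_1,y_2\ge x^{k/3}\ge(y_1y_2)^{1/(6\ell)}$, and each $y_t$ determines the corresponding product of the $u_n$. For $y_1$ and $y_2$ in dyadic ranges of sizes $Y_1$ and $Y_2$, Lemma \ref{sidon}(iii) allows
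$$\ll Y_1Y_2\min\{Y_1,Y_2\}^{-1/2}\ll(Y_1Y_2)^{1-1/(12\ell)}$$
values of $m'$. Summing over the ranges, we may replace every $\Delta_h(U)$ by $O_\ell(U^{1-1/(13\ell)})$. Since $qm'+a\ge x^2$, we may replace it by $0$ when $U<x$. Then $\Theta\ll_\ell x^{\kappa-1/(26\ell)}$, so $\Theta\le1$ for large $x$.

\emph{Step 5: conclusion.} Put $V_j=b\sum_{n\in S_j}\tilde\bv_n$. The sum of $\tilde\bv_n$ over $S_{jl}$ has mean $V_j$ and variance $O(1)$. We can therefore fix the sets $S_{jl}$ so that all these sums are $V_j+O(1)$ and $\mathcal R\ll1$. By \eqref{own}, the $X(u_n)$ with $n\in S'$ are independent and uniformly distributed. So the event
$$\sum_{n\in S'}|\omega_nX(u_n)-1|\,|\bv_n|\le1$$
has probability bounded below in terms of $x$ and $\Lambda$. By \eqref{cond}, on at least half of this event we have, for a given $M\ge x^\ell$,
$$\sup_{\theta\in\mathcal Q}\Big|\tilde\Phi_X(\theta)-\sum_{j,l}e^{ie_j\theta_{jl}}V_j\Big|\le K,$$
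where $K$ does not depend on $\Lambda$, $b$ or $x$. Put $R=K+B+2$ and choose the parameters so that $c_0m_0\ge R$. Apply Lemma \ref{vander} to the measures with mass $b(n+\alpha)^{-\sigma}$ at $\log(n+\alpha)/\log x$ for $n\in S_j$, and divide the resulting phases by $e_j$. This gives a family with $|\tilde G_X(w)-Rw|\le K$ on the above event. If $\sup|G-G_X|\le2$, then \eqref{brouwer} shows that $\tilde G$ takes the value $\tilde\ba$, as required.
\end{proof}

The third construction is for parameters which cannot be told from a rational number at height $T$. As in \cite{Gon,Bag}, it uses the decomposition into Euler products.

\begin{lemma}\label{euler}
Let $\beta=a/q\in(0,1)$ in lowest terms, with $q\ge3$, and let $K>0$. There is $L=L(\beta,K)$ with the following property. In the model of $\beta$, for $M\ge L$ and every twist with $\sum_n|\omega_n\bv_n-\bv(n+\beta)|\le K$, there is an $L$-family with $\Prob(\ba\in G_X(\B))\ge1/L$.
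\end{lemma}

\begin{proof}
Write $[f]=(f^{(k)}(\sigma))_{0\le k\le N}$, so that $\bv(y)=[y^{-s}]$. Products, exponentials and logarithms of functions induce smooth operations on these vectors. Let $E_X(s)$ be the absolutely convergent sum of $X(u_n)(n+\beta)^{-s}$ over those $n$ for which $qn+a$ has no prime factor exceeding $qM+a$. Then
$$E_X(s)=\frac{\overline{X(q)}\,q^s}{\varphi(q)}\sum_{\chi\bmod q}\overline\chi(a)\exp l_{\chi,X}(s),\qquad l_{\chi,X}(s)=-\sum_{p\le qM+a}\log\Big(1-\frac{\chi(p)X(p)}{p^s}\Big).$$
Put $R=B+K+1$. For $w\in\B$ let $f_w$ be the polynomial of degree at most $N$ with $[f_w]=Rw$. Let $K'=q^2R$, and define $\mathbf l_\chi(w)$ to be
$$\big[\log\big(\varphi(q)q^{-s}f_w(s)+(\varphi(q)-1)K'\big)\big]\quad\text{for }\chi=\chi_0,\qquad\big[\log(-\chi(a)K')\big]\quad\text{for }\chi\ne\chi_0.$$
Since $\varphi(q)\ge2$, the argument of the first logarithm has real part at least $1$ at $s=\sigma$. So the $\mathbf l_\chi$ are smooth functions of $w$. If $X(q)=1$ and $[l_{\chi,X}]=\mathbf l_\chi(w)$ for all $\chi$, then $[E_X]=Rw$. Hence there is $\delta>0$ such that $|[E_X]-Rw|\le1/2$ whenever these equations hold up to errors of at most $\delta$.

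Let $P_0>q$ be large. By the orthogonality of characters there are smooth functions $\mathbf z_j(w)$, indexed by the reduced classes $j$ modulo $q$, such that
$$\sum_j\chi(j)\mathbf z_j(w)=\mathbf l_\chi(w)+\sum_{p\le P_0}\big[\log(1-\chi(p)p^{-s})\big]\qquad\text{for all }\chi.$$
Lemma \ref{steer} provides $P$ and Lipschitz phases $\theta_p(w)$, for $P_0<p\le P$, with
$$\sum_{P_0<p\le P,\ p\equiv j\bmod q}e^{i\theta_p(w)}\bv(p)=\mathbf z_j(w)+o(1).$$
Here $o(1)$ refers to $P_0\to\infty$ and is uniform in $w$. Put $\theta_p=0$ for $p\le P_0$ and $\nu=(\ord_p)_{p\le P}$. This defines the family.

Let $M\ge P$. The higher powers of the primes $p>P_0$ contribute $o(1)$ to $[l_{\chi,X}]$. The linear terms with $p>P$ have mean square $o(1)$, and are independent of the $X(p)$ with $p\le P$. Fix $P_0$ large enough in terms of $\delta$. We require that these linear terms be small, and that $X(p)$ be sufficiently close to $1$ for all $p\le P$. This event has probability at least some $c_1>0$ independent of $M$. On it, the translated character $X'=Xe^{i\theta(w)\cdot\nu}$ satisfies $|[E_{X'}]-Rw|\le1/2$ for all $w\in\B$.

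For large $M$, \eqref{max} shows that the terms of $[E_{X'}]$ with $n>M$ have sum at most $1/2$, for all $w$, outside an event of probability $c_1/2$. So $\sup|G_X(w)-Rw|\le K+1=R-B$ with probability at least $c_1/2$, and \eqref{brouwer} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mathcal E=\mathcal E(M_0)$ be the finite set of Lemma \ref{generic}. Constants depending on $\beta\in\mathcal E$ are admissible from now on. We take $\delta_0\le A/2$ so small that $\mathcal E$ does not meet $(1,1+\delta_0]$.

If $\beta\notin\mathcal E$, Lemmas \ref{generic} and \ref{fine} give $p(\tau)\gg\eps^r$ for every $\tau$. If $\beta\in\mathcal E$ is irrational, Lemmas \ref{special} and \ref{fine} give the same bound.

There remains $\beta=a/q\in\mathcal E$, with $\beta\le1$. Put $\delta=\alpha-\beta$. Multiplying a twist by $(n+\beta)^{it}$ does not change the law of $F$, since $\gamma\mapsto\gamma^{it}$ is a character. Take the $L$-family of Lemma \ref{special}, which is also a family for the ordinary model of $\beta$. By \eqref{max} there is $M_4\ge L$ such that, for every twist, the terms with $n>M_4$ contribute at most $1$ to $G_X$, uniformly on $\B$, outside an event of probability $1/(2L)$. Assume $M\ge M_4$ and put $Y=2\pi\prod_{n\le M_4}(qn+a)$.

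Suppose that $T|\delta|\ge Y$. Let $y$ be uniformly distributed on $[0,Y]$ and independent of $X$. The vector $(X(n+\beta)e^{-iy/(n+\beta)})_{n\le M_4}$ has the same Fourier coefficients as $(X(u_n))_{n\le M_4}$ in the extended model, and hence the same law. Now $p(\tau+y/\delta)$ can be computed with the twist
$$(n+\alpha)^{-i(\tau+y/\delta)}(n+\beta)^{iy/\delta}=(n+\alpha)^{-i\tau}e^{-iy/(n+\beta)}\big(1+O(Y|\delta|)\big).$$
If $\delta_0$ is small enough, the error term changes the sum over $n\le M_4$ by at most $1$. Lemma \ref{special}, applied with $M_4$ in place of $M$, therefore shows that $\ba\in G_X(\B)$ with probability at least $1/(2L)$ in $(y,X)$. For a proportion at least $1/(4L)$ of the values $y$, the probability in $X$ is then at least $1/(4L)$. By Lemma \ref{fine},
$$\frac1Y\int_0^Yp(\tau+y/\delta)\,\mathrm dy\gg\eps^r\qquad\text{for every }\tau.$$
Disjoint subintervals of length $Y/|\delta|$ cover at least half of $[T,2T]$, which settles this case.

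Suppose finally that $T|\delta|<Y$. If $C_0\ge Y$, then $\beta\ne1/2,1$, so $q\ge3$. For $\tau\in[T,2T]$ we compute $p(\tau)$ with the twist
$$\omega_n=(n+\alpha)^{-i\tau}(n+\beta)^{i\tau}=1+O\big(Y/(n+1)\big).$$
Then $\sum_n|\omega_n\bv_n-\bv(n+\beta)|\ll1$, and Lemmas \ref{euler} and \ref{fine} give $p(\tau)\gg\eps^r$.
\end{proof}

The second auxiliary theorem leads from the model back to real shifts.

\begin{theorem}\label{T4}
Let $\eps>0$ be sufficiently small and $M=\lceil\eps^{-(2r+6)/(2\sigma-1)}\rceil$. There are $\beta$ with $|\alpha-\beta|\le\eps$ and $T_0\ge1$ with $\log T_0\ll\eps^{-2/(2\sigma-1)-\eta}$ such that, for all real $\tau$,
$$\frac1{T_0}\meas\big\{t\in[0,T_0]:|Z_M(\tau+t)-\ba|<2\eps\big\}\ge p(\tau)-O(\eps^{r+1}).$$
For algebraic $\alpha$ one may instead have $\log T_0\ll(d(\alpha)+\log H(\alpha))\eps^{-1/(2\sigma-1)-\eta}$.
\end{theorem}

\begin{proof}
Put
$$D=2\big\lceil\eps^{-\frac1{2\sigma-1}-\frac\eta4}\big\rceil,\qquad M'=\big\lfloor\eps^{-\frac2{2\sigma-1}-\frac\eta2}\big\rfloor,\qquad\eta'=\frac{(2\sigma-1)\eta}8,$$
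and take $\beta$ and $T_0$ from Lemma \ref{approx}. They have the stated sizes. We compare two probability measures on the torus of unimodular vectors $(y_n)_{n\le M}$. Let $\E_1$ be the mean for $y_n=(n+\alpha)^{-i(\tau+t)}$ with $t\in[0,T_0]$, and $\E_2$ the mean for $y_n=(n+\alpha)^{-i\tau}X(u_n)$. By \eqref{fourier}, their Fourier coefficients of total degree at most $D$ differ by at most $e^{-3D}$.

Let $\xi\in\R^r$ with $|\xi|\le\eps^{-1-\eta'}$. Write the real inner product $\langle\xi,\sum y_n\bv_n\rangle$ as $f_1+f_2$, where $f_1$ contains the terms with $n\le M'$. Since $\eta'+(1-\sigma)\eta/2<\eta/4$, we have for small $\eps$
$$|\xi|\sum_{n\le M'}|\bv_n|\le\frac D{20},\qquad|\xi|^2\sum_{n>M'}|\bv_n|^2\le\eps^{\eta'}.$$
By Lemma \ref{moments} there is a constant $k$ with $\E_2f_2^{2k}\ll M\eps^{k\eta'}\ll\eps^{r+1}$. Let $P_1$ and $P_2$ be the Taylor expansions of $e^{if_1}$ and $e^{if_2}$, truncated below the degrees $D/2$ and $2k$ respectively. Then
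$$|e^{i(f_1+f_2)}-P_1P_2|\le e^{-D/2}+2f_2^{2k}$$
on the whole torus. Both $P_1P_2$ and $f_2^{2k}$ are trigonometric polynomials of degree at most $D$, and the absolute values of their coefficients have sum at most $e^{D/20}\eps^{-O(1)}\le e^D$. For each of them the two means differ by at most $e^{-2D}$. Consequently
\begin{equation}\label{char}
\E_1e^{i(f_1+f_2)}-\E_2e^{i(f_1+f_2)}\ll\eps^{r+1}.
\end{equation}
Fix a smooth $\phi:\R^r\to[0,1]$ which equals $1$ on $\B$ and vanishes for $|z|\ge2$. Express $\phi((\sum y_n\bv_n-\ba)/\eps)$ by Fourier inversion. The integral of $|\widehat\phi|$ outside the ball of radius $\eps^{-\eta'}$ is $O(\eps^{r+1})$, and inside this ball \eqref{char} applies. So the two means of this function differ by $O(\eps^{r+1})$, and the theorem follows.
\end{proof}

\section{Proofs of Theorem \ref{T1} and Theorem \ref{T2}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
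After adjusting $c$ and $C$, it suffices to treat small $\eps$ and to reach the precision $3\eps$. Take $M$, $\beta$ and $T_0$ from Theorem \ref{T4}. If $C$ is large, \eqref{height} implies $T\ge M$ and $T\ge\eps^{-r-1}T_0$, and the hypotheses of Theorem \ref{T3} hold. Let $\mathcal T=\{\tau:|Z_M(\tau)-\ba|<2\eps\}$. By Theorems \ref{T4} and \ref{T3},
\begin{align*}
\meas(\mathcal T\cap[T,2T])&\ge\int_T^{2T}\frac1{T_0}\meas\{t\in[0,T_0]:\tau+t\in\mathcal T\}\,\mathrm d\tau-T_0\\
&\ge\int_T^{2T}p(\tau)\,\mathrm d\tau-O(\eps^{r+1}T)\gg\eps^rT.
\end{align*}
By Lemma \ref{trunc}, the set of $\tau\in[T,2T]$ with $|Z(\tau)-Z_M(\tau)|\ge\eps$ has measure $\ll\eps^{-2}M^{1/2-\sigma}T\le\eps^{r+1}T$. Hence $|Z(\tau)-\ba|<3\eps$ on a subset of $[T,2T]$ of measure $\gg\eps^rT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Repeat the argument with the last assertion of Theorem \ref{T4}. The condition on $T$ in Theorem \ref{T3} is automatic here, because Liouville's inequality gives
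$$\min\{|\alpha-1/2|,1-\alpha\}\ge\exp\big(-O(d(\alpha)+\log H(\alpha))\big)$$
for algebraic $\alpha\ne1/2,1$.
\end{proof}

\section{Concluding Remarks}\label{remarks}

The order of magnitude in \eqref{main} is optimal for every $\alpha$. By Fubini's theorem, the integral of $\meas(\mathcal M_T(\alpha,\ba,\eps))$ over $\ba\in\C^{N+1}$ equals $(\pi\eps^2)^{N+1}T$. So this measure is $O(\eps^{2N+2}T)$ for at least half of the targets $|\ba|\le B$.

The parameters $1/2$ and $1$ are true exceptions. The limiting distribution of $\zeta(\sigma+i\tau)$ is that of the random Euler product $\prod_p(1-X(p)p^{-\sigma})^{-1}$ (see \cite{JW}), whose reciprocal has finite moments of all orders. Thus the shifts with $\zeta(\sigma+i\tau)=O(\eps)$ have upper density $O_j(\eps^j)$ for every $j$, and \eqref{main} fails for $\alpha=1$ and $a_0=0$. Since $\partial_\alpha\zeta(s;\alpha)=-s\zeta(s+1;\alpha)$, it also fails for $\alpha=1-\eps/T$ when $\eps$ is small and $T$ is large. The same argument applies at $1/2$. Hence the last two terms in \eqref{height} cannot be omitted.

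Two questions remain open here. The first is the dependence of $c$ and $C$ on $B$. It is effective, but we have not made it explicit, whereas \cite{SS} has explicit conditions on $\ba$ for the parameters treated there. The second is the true size of the height. The curve $Z([T,2T])$ has length $O(T)$, by Lemma \ref{trunc} with $N+1$ in place of $N$. Its $\eps$-neighbourhood therefore has volume $O(\eps^{2N+1}T)$, and $T\gg\eps^{-2N-1}$ is necessary for all targets $|\ba|\le B$ to be reached. A polynomial bound may well be the truth. Our method cannot give one, because it uses Fourier coefficients of degree at least $1/\eps$ in \eqref{fourier}.

\end{document}
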